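\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}

\title{The Odlyzko--Poonen conjecture without independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let the coefficients of a polynomial be consecutive terms of a stationary, ergodic and integrable sequence of random integers. We prove that if the sequence has positive entropy, then the polynomial is irreducible up to a factor whose degree is bounded in probability. If no term of the sequence is determined by all the others, then the polynomial, conditioned to have nonzero constant coefficient, is irreducible with probability tending to one. The results are unconditional and require neither independence nor mixing.
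\end{abstract}

\maketitle

\section{Introduction}

For a sequence $\xi=(\xi_j)_{j\in\Z}$ of random integers and $n\ge1$, let
\[
P_n(x)=\xi_0+\xi_1x+\dots+\xi_nx^n .
\]
The conjecture of Odlyzko and Poonen \cite{OP93} concerns independent fair bits conditioned on $\xi_0=\xi_n=1$, and predicts that $P_n$ is then irreducible with high probability. Konyagin \cite{Kon99} excluded factors of degree up to $cn/\log n$ in this model. Breuillard and Varj\'u \cite{BV19} treated general coefficient laws under the Riemann hypothesis for Dedekind zeta functions. Without that hypothesis, Bary-Soroker and Kozma \cite{BSK20} handled the uniform law on $\{1,\dots,210\}$, and Bary-Soroker, Koukoulopoulos and Kozma \cite{BSKK23} handled all intervals of at least $35$ integers. Coefficients $\pm1$ were treated along special degrees in \cite{BSHKP}, and \cite{BBK26} contains recent progress on the Galois group. In September 2026, Kogler \cite{Kog26} settled the original conjecture by an argument that is particular to $0,1$ polynomials.

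These proofs all use independence, in order to control the distribution of $P_n$ modulo primes. We show that irreducibility has a more general cause, namely entropy. Throughout, a \emph{process} is a stationary ergodic sequence $\xi$ of integer random variables with $\E|\xi_0|<\infty$, and \emph{irreducible} means irreducible over $\Q$.

\begin{theorem}\label{thm:main}
Let $\xi$ be a process such that $\xi_0$ is not almost surely equal to a function of $(\xi_j)_{j\ne0}$. Then, as $n\to\infty$,
\[
\Prob(P_n\text{ is irreducible}\mid \xi_0\ne0)\longrightarrow1 .
\]
\end{theorem}

The hypothesis holds for ergodic Gibbs measures with finite energy on a finite set of at least two integers. It holds for any process that is a Markov chain admitting two different paths of length two with the same endpoints. It also holds for the sum of an arbitrary process and an independent, nonconstant, integrable i.i.d.\ noise. Independent coefficients with any nonconstant integrable law are a special case.

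Our second result needs only unpredictability from one side. The \emph{entropy} of a process is $h=H(\xi_0\mid\xi_1,\xi_2,\dots)$. It is positive exactly when $\xi_0$ is not almost surely a function of the later terms. Let $m$ be the uniform probability measure on the unit circle $\T$, and write $M(f)=\exp\int\log|f|\,dm$ for the Mahler measure.

\begin{theorem}[Irreducibility up to a bounded factor]\label{thm:entropy}
Let $\xi$ be a process of positive entropy. There are constants $K,C$ such that almost surely, for all large $n$, we can write $P_n=JI$ with $J,I\in\Z[x]$, where
\[
I\text{ is irreducible},\qquad M(J)\le K,\qquad \deg J\le C\log n .
\]
Moreover, for every $\varepsilon>0$ there is a finite set $\mathcal J\subset\Z[x]\setminus\{0\}$ such that, for all large $n$, such a factorization exists with $J\in\mathcal J$ with probability at least $1-\varepsilon$.
\end{theorem}

Thus, for a process of positive entropy, fixed divisors are the only obstruction to irreducibility. This is in line with the heuristic of \cite{BBBSWW18} that reducibility is governed by factors of low degree.

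The entropy hypothesis cannot be dropped, as the constant sequence $\xi_j=1$ shows. Nor can the factor $J$ be removed. Take any $J=\sum_{i=0}^dc_ix^i\in\Z[x]$ with $c_0\neq0$, and put $\xi_j=\sum_ic_i\eta_{j-i}$ for independent fair bits $\eta_j$. This process has entropy $\log2$. Suppose that $n\ge d$, that $\eta_0=1$, and that $\eta_j=0$ for $-d\le j<0$ and for $n-d<j\le n$. Then $\xi_0\ne0$ and $J$ divides $P_n$, and this event has probability $2^{-2d-1}$. So positive entropy does not suffice in Theorem~\ref{thm:main}, even for finitely dependent processes.

We now outline the proofs. Both theorems rest on the following statement, in which no probability appears.

\begin{theorem}\label{thm:count}
For every $\varepsilon>0$ there is $\delta>0$, and for every $B\ge1$ there is then $K\geq 1$, such that the following holds for all large $n$. Among the polynomials $P=\sum_{j=0}^np_jx^j\in\Z[x]$ with
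\begin{equation}\label{eq:size}
\sum_{j:\,|p_j|>B}|p_j|\le\delta n,
\end{equation}
all but at most $e^{\varepsilon n}$ can be written as $P=JI$ with $J,I\in\Z[x]$, $I$ irreducible and $M(J)\le K$.
\end{theorem}

Condition \eqref{eq:size} holds in particular when all coefficients are bounded by $B$. Since $\varepsilon$ is arbitrary, the exceptional set is negligible for every source of positive entropy, however small that entropy is.

A polynomial satisfying \eqref{eq:size} has Mahler measure at most $2\delta n$ when $n$ is large. In any factorization, one of the two factors therefore has Mahler measure at most $\sqrt{2\delta n}$. We take a union bound over all candidates for this factor, whatever their degree. To count them, we show that every polynomial $A$ of degree at most $n$ satisfies $|A|\le M(A)w$ on $\T$, where the \emph{envelope} $w$ has bounded Mahler measure and comes from a short list. Few integer polynomials fit under a given envelope, by a lattice point estimate. The same estimate shows that a polynomial of large Mahler measure has few multiples with small coefficients, and Theorem~\ref{thm:count} follows.

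To deduce Theorem~\ref{thm:entropy}, we note that a divisor of degree $d$ determines $d$ of the coefficients from the others, which costs entropy $hd$. For Theorem~\ref{thm:main}, we exclude the finitely many remaining divisors by changing one coefficient at a time. In Section~\ref{sec:adaptive} we also obtain a sharp exponential bound for coefficients chosen by an adaptive adversary.

Theorem~\ref{thm:main} gives no rate of convergence, so it does not recover the asymptotic expansion of \cite{Kog26}. We do not address Galois groups or Lehmer's problem, and we do not know whether the condition $\E|\xi_0|<\infty$ is necessary.

\subsection*{Sources of the ideas}
A union bound over divisors of small Mahler measure was used for factors of small degree in \cite{Kon99} and \cite{BV19}. The problem of counting integer polynomials by Mahler measure is studied in \cite{DK98} and \cite{CV01}. Lemma~\ref{lem:lattice} combines the easy half of Szeg\H o's extremal theorem with the theta function method for counting lattice points, as in \cite{MO90}. Szeg\H o's theorem is applied to integer-valued stationary processes in \cite{BSW18}. Proposition~\ref{prop:root} is a Littlewood--Offord type statement, proved by the finite energy argument familiar from percolation.

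\section{Proof of Theorem~\ref{thm:count}}

We write $\|\cdot\|_2$ for the norm of $L^2(m)$. Recall that $M$ is multiplicative and that $M(f)\le\|f\|_2$. Recall also that $M(A)\ge1$ if $A$ is a monic polynomial or a nonzero integer polynomial.

We use the following bound on the metric entropy of monotone functions, which goes back to Birman and Solomjak; see \cite[Theorem 2.7.5]{vdVW96}. \emph{There is an absolute constant $C_0$ such that, for $0<\epsilon\le1$, the nondecreasing functions $[0,1]\to[0,1]$ can be partitioned into at most $e^{C_0/\epsilon}$ classes, each of diameter at most $\epsilon$ in $L^2[0,1]$.}

The next proposition constructs the envelopes.

\begin{proposition}\label{prop:envelope}
There is an absolute constant $C_1$ with the following property. For all integers $1\le L\le n$ there is a family $\mathcal W$ of at most $e^{C_1n/L}$ measurable functions $w:\T\to(0,\infty)$, each bounded away from $0$ and $\infty$, such that
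\begin{enumerate}
\item $M(w)\le e^{203L}$ for every $w\in\mathcal W$;
\item for every nonzero $A\in\C[x]$ of degree at most $n$, there is $w\in\mathcal W$ with $|A|\le M(A)w$ on $\T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z\in\T$. Then $|z-\alpha|$ equals $|\alpha|\,|1-z/\alpha|$ if $|\alpha|\ge1$, and it equals $|1-\bar\alpha z|$ if $|\alpha|<1$. Hence
\[
|A(z)|=M(A)\prod_{i=1}^n|1-\beta_iz|\qquad\text{with all }|\beta_i|\le1,
\]
where we pad with $\beta_i=0$ if $\deg A<n$. Put $r=e^{-L/n}$ and define real harmonic functions $u,v$ on the disc $|z|<1/r$ by
\[
u(z)+\mathrm i\,v(z)=\sum_{i=1}^n\log(1-r\beta_iz),
\]
using the principal branch. For $|\zeta|\le1$ we have $|1-\zeta|\le|r^{-1}-\zeta|=r^{-1}|1-r\zeta|$. Applying this twice to each factor gives
\begin{equation}\label{eq:inward}
|A(z)|\le M(A)\exp\bigl(2L+u(rz)\bigr)\qquad(z\in\T).
\end{equation}

We first approximate $u$ in $L^2(m)$, using the fact that $v$ is monotone up to a linear term. We have $|v|\le\pi n/2$. Since $\operatorname{Re}\frac1{1-\zeta}\ge\frac12$ for $|\zeta|<1$, we also have
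\[
\frac{d}{d\theta}v(e^{\mathrm i\theta})
=\sum_{i=1}^n\Bigl(1-\operatorname{Re}\frac1{1-r\beta_ie^{\mathrm i\theta}}\Bigr)\le\frac n2 .
\]
Therefore
\[
\psi(t)=\frac14+\frac t2-\frac{v(e^{2\pi \mathrm it})}{2\pi n}
\]
is a nondecreasing function from $[0,1]$ to $[0,1]$. Apply the entropy bound with $\epsilon=L/(2\pi n)$. It divides the polynomials $A$ into at most $e^{2\pi C_0n/L}$ classes, such that within a class the functions $v$ are at distance at most $L$ in $L^2(m)$.

Choose a representative in each class, and let $u_0,v_0$ belong to the representative of the class of $A$. The function $g=(u-u_0)+\mathrm i(v-v_0)$ is holomorphic near the closed unit disc and vanishes at $0$, so $\int g^2\,dm=0$. Taking real parts gives
\[
\|u-u_0\|_2=\|v-v_0\|_2\le L .
\]

We next turn this into a pointwise bound. For $z\in\T$ let
\[
F(z)=\int_\T\frac{1-r^2}{|\zeta-rz|^2}\,|u(\zeta)-u_0(\zeta)|\,dm(\zeta).
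\]
By Poisson's formula and Fubini's theorem,
\begin{equation}\label{eq:poisson}
u(rz)\le u_0(rz)+F(z)\qquad\text{and}\qquad\int F\,dm\le L .
\end{equation}
Divide $\T$ into $q=\lceil n/L\rceil\le 2n/L$ equal arcs $\Gamma_1,\dots,\Gamma_q$. Each has length at most $2\pi L/n\le4\pi(1-r)$. If $z,z'$ lie in the same arc and $\zeta\in\T$, then
\[
|\zeta-rz'|\le|\zeta-rz|+4\pi(1-r)\le(1+4\pi)|\zeta-rz| .
\]
It follows that $F(z)\le(1+4\pi)^2F(z')\le200F(z')$, and so $\sup_{\Gamma_j}F\le200q\int_{\Gamma_j}F\,dm$. Consequently the nonnegative integers $k_j=\lceil L^{-1}\sup_{\Gamma_j}F\rceil$ satisfy
\begin{equation}\label{eq:steps}
k_1+\dots+k_q\le201q .
\end{equation}

Let $\mathcal W$ consist of the functions
\[
w(z)=\exp\bigl(2L+u_0(rz)+Lk_j\bigr)\qquad(z\in\Gamma_j),
\]
where $u_0$ comes from one of the representatives and $(k_j)$ is any vector of nonnegative integers satisfying \eqref{eq:steps}. There are $\binom{202q}{q}\le2^{202q}$ such vectors, which gives the bound on $|\mathcal W|$. Property (2) follows from \eqref{eq:inward} and \eqref{eq:poisson}. Finally, the mean of $u_0(rz)$ over $\T$ is $u_0(0)=0$, so $\log M(w)\le2L+201L$.
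\end{proof}

We now count the integer polynomials that are small with respect to a weight. We use repeatedly that, for $\lambda\ge1$,
\begin{equation}\label{eq:theta}
\sum_{a\in\Z}e^{-\lambda a^2}\le\sum_{a\in\Z}e^{-\lambda|a|}\le1+4e^{-\lambda}\le\exp(4e^{-\lambda}).
\end{equation}

\begin{lemma}\label{lem:lattice}
Let $\varphi$ be a bounded measurable function on $\T$ with $M(\varphi)>0$. For all $R>0$ and $\lambda\ge1$, the number of $A\in\Z[x]$ with $\deg A\le n$ and $\|A\varphi\|_2\le R$ is at most
\[
\exp\Bigl(\frac{\lambda R^2}{M(\varphi)^2}+4(n+1)e^{-\lambda}\Bigr).
\]
\end{lemma}

\begin{proof}
Equip $\R[x]$ with the inner product $\operatorname{Re}\int f\bar g\,|\varphi|^2\,dm$, and let $Q_k$ be the monic orthogonal polynomial of degree $k$. Then
\[
\|Q_k\varphi\|_2\ge M(Q_k)M(\varphi)\ge M(\varphi).
\]
Write $A=\sum_{k=0}^na_kx^k=\sum_{k=0}^nc_kQ_k$. By orthogonality, $\|A\varphi\|_2^2\ge M(\varphi)^2\sum_kc_k^2$. Since the $Q_k$ are monic, $c_k-a_k$ is a real linear form in $a_{k+1},\dots,a_n$.

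The periodic function $t\mapsto\sum_{a\in\Z}e^{-\lambda(a+t)^2}$ has positive Fourier coefficients, so it is largest at $t=0$. Summing over $a_0$, then over $a_1$, and so on, we obtain from \eqref{eq:theta} that
\[
\sum_{A\in\Z[x],\ \deg A\le n}\exp\Bigl(-\frac{\lambda\|A\varphi\|_2^2}{M(\varphi)^2}\Bigr)\le\exp\bigl(4(n+1)e^{-\lambda}\bigr).
\]
Each polynomial to be counted contributes at least $\exp(-\lambda R^2/M(\varphi)^2)$ to the sum.
\end{proof}

Let $N(n,T)$ be the number of nonzero $A\in\Z[x]$ with $\deg A\le n$ and $M(A)\le T$. It is finite, because the coefficients of such a polynomial are bounded by $2^nT$.

\begin{lemma}\label{lem:few}
For every $\eta>0$ there is $\tau\in(0,1]$ such that $N(n,\tau\sqrt n)\le e^{\eta n}$ for all large $n$. In particular, for every $K$ we have $N(d,K)=O_{K,\eta}(e^{\eta d})$ for all $d\ge0$.
\end{lemma}

\begin{proof}
Fix $L$ and let $n\ge L$. By Proposition~\ref{prop:envelope}, every polynomial to be counted satisfies $\|A/w\|_2\le\tau\sqrt n$ for some $w\in\mathcal W$. Moreover $M(1/w)\ge e^{-203L}$. Lemma~\ref{lem:lattice} with $\varphi=1/w$ gives
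\[
\log N(n,\tau\sqrt n)\le\frac{C_1n}L+4(n+1)e^{-\lambda}+\lambda e^{406L}\tau^2n .
\]
Choose $L$ and $\lambda$ so large that each of the first two terms is at most $\eta n/3$. Then choose $\tau$ so small that the same holds for the third. The last assertion follows because $K\le\tau\sqrt d$ for large $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $\eta=\varepsilon/4$, take $\tau$ from Lemma~\ref{lem:few}, and fix $\lambda\ge1$ with $8e^{-\lambda}\le\eta/2$. Set
\[
\delta=\min\Bigl(\frac{\tau^2}2,\frac\eta{2\lambda}\Bigr),\qquad T=\tau\sqrt n .
\]
Given $B$, choose $K\ge1$ with $8\lambda B^2/K^2\le\eta/2$. For large $n$ we have $K^2\le T$, and every $P$ satisfying \eqref{eq:size} has
\[
M(P)\le\|P\|_2\le B\sqrt{n+1}+\delta n\le T^2 .
\]

We first count the polynomials $P$ satisfying \eqref{eq:size} that have a divisor $D$ in $\Z[x]$ with
\begin{equation}\label{eq:middle}
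K<M(D)\le T .
\end{equation}
There are at most $e^{\eta n}$ choices for $D$. Call $\sum_{j:\,|p_j|>B}p_jx^j$ the \emph{large part} of $P$. The absolute values of its coefficients sum to at most $\delta n$. By \eqref{eq:theta}, the number of possible large parts is therefore at most
\[
\exp\bigl(\lambda\delta n+4(n+1)e^{-\lambda}\bigr)\le e^{\eta n}.
\]
Now fix $D$ and the large part. If $P$ and $P_0$ both have these data, then $P-P_0=AD$ with $A\in\Z[x]$, $\deg A\le n$ and $\|AD\|_2\le2B\sqrt{n+1}$. By Lemma~\ref{lem:lattice} with $\varphi=D$, the number of such $P$ is at most
\[
\exp\Bigl((n+1)\Bigl(\frac{4\lambda B^2}{K^2}+4e^{-\lambda}\Bigr)\Bigr)\le e^{\eta n}.
\]
In total, at most $e^{3\eta n}$ of our polynomials have a divisor satisfying \eqref{eq:middle}.

Now let $P\notin\{0,1,-1\}$ satisfy \eqref{eq:size} and have no such divisor. Factor it into prime elements of $\Z[x]$ as
\[
P=\pm I_1\cdots I_s,\qquad M(I_1)\ge\dots\ge M(I_s)\ge1,
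\]
and put $J=P/I_1$. We claim that $M(J)\le K$. Otherwise, let $t\ge2$ be minimal such that $D=I_2\cdots I_t$ has $M(D)>K$. If $t=2$, then $M(D)^2\le M(I_1)M(I_2)\le T^2$. If $t>2$, then $M(I_t)\le M(I_2)\le K$, and hence $M(D)\le K^2\le T$. In both cases $D$ satisfies \eqref{eq:middle}, a contradiction.

Thus $P=JI_1$ is a factorization of the required kind unless $I_1$ is constant. In that case we may take $I_1$ to be a prime number, and it is at most $M(P)\le n$. This leaves at most $nN(n,K)\le ne^{\eta n}$ possibilities for $P$. The total number of exceptions is at most $3+ne^{\eta n}+e^{3\eta n}$, which is below $e^{\varepsilon n}$ for large $n$.
\end{proof}

\subsection{Application to adaptively chosen coefficients}\label{sec:adaptive}

Theorem~\ref{thm:count} also applies without stationarity. Suppose that an adversary generates the coefficients one at a time, starting from $\xi_n$, and chooses the law of each after seeing the preceding ones. This is a version of the sources of Santha and Vazirani \cite{SV86}.

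\begin{corollary}\label{cor:adaptive}
Let $B\ge1$ and $0<p<p'<1$. Let $\xi_0,\dots,\xi_n$ be integer random variables with $|\xi_j|\le B$ and
\[
\Prob(\xi_j=a\mid\xi_{j+1},\dots,\xi_n)\le p\qquad\text{for all }j\text{ and }a .
\]
Then, for $1\le k\le n$, the polynomial $P_n$ is nonzero and has an irreducible factor of degree greater than $n-k$ with probability at least $1-C(p')^k$. The constant $C$ depends only on $B,p,p'$.
\end{corollary}

The base $p'$ cannot be taken smaller than $p$, since $k$ leading coefficients may vanish with probability $p^k$. For fair bits and $0<\theta<1$, the corollary shows that $2^{\theta n+o(n)}$ of the $0,1$ polynomials of degree at most $n$ have no irreducible factor of degree above $\theta n$.

\begin{proof}
Choose $\varepsilon>0$ with $pe^{2\varepsilon}\le p'$, and take $K$ from Theorem~\ref{thm:count}. By enlarging $C$ we may assume that $n$ is large. The exceptional set of that theorem has probability at most $e^{\varepsilon n}p^{n+1}\le(p')^k$.

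Outside this set, write $P_n=JI$ as in the theorem, and put $d=\deg J$ and $t=n-\deg P_n$. Then $\deg I=n-d-t$. Fix $J$ and $t$. The top $t$ coefficients must vanish. The bottom $d$ coefficients are determined by the others, since $J$ divides no nonzero polynomial of degree less than $d$. So the pair $(J,t)$ occurs with probability at most $p^{d+t}$. By Lemma~\ref{lem:few}, the pairs with $d+t\ge k$ contribute at most
\[
\sum_{d+t\ge k}N(d,K)\,p^{d+t}\ll\sum_{l\ge k}(l+1)(pe^{\varepsilon})^l\ll(p')^k. \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:entropy}}

We realize the process on $\Z^\Z$ with the shift $\sigma$, so that $\xi_j=\xi_0\circ\sigma^j$. Let $\mathcal F_d$ be the $\sigma$-algebra generated by the $\xi_j$ with $j\ge d$. We begin with a standard conditional form of the Shannon--McMillan--Breiman theorem.

\begin{lemma}\label{lem:information}
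Let $\xi$ be a process of entropy $h$, and let $0<2c<h$. There are events $E_1,E_2,\dots$ such that almost surely $E_d$ occurs for all large $d$, and such that the following holds. If $S\subset\Z^d$ is an $\mathcal F_d$-measurable random set with at most $s$ elements, then
\[
\Prob\bigl(E_d\cap\{(\xi_0,\dots,\xi_{d-1})\in S\}\bigr)\le se^{-2cd}.
\]
\end{lemma}

\begin{proof}
For $a\in\Z^d$, let $\rho_d(a)=\Prob((\xi_0,\dots,\xi_{d-1})=a\mid\mathcal F_d)$, and put $Y_d=\rho_d(\xi_0,\dots,\xi_{d-1})$. The chain rule for conditional probabilities and stationarity give $Y_d=\prod_{j=0}^{d-1}Y_1\circ\sigma^j$ almost surely. As $\E[-\log Y_1]=h$, Birkhoff's theorem gives $-d^{-1}\log Y_d\to h$ almost surely. So the events $E_d=\{Y_d\le e^{-2cd}\}$ almost surely occur for all large $d$. Conditionally on $\mathcal F_d$, the probability in the statement is the sum of $\rho_d(a)$ over those $a\in S$ with $\rho_d(a)\le e^{-2cd}$.
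\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Fix $c$ and $(E_d)$ as in Lemma~\ref{lem:information}. Take $\delta$ from Theorem~\ref{thm:count} with $c$ in place of $\varepsilon$. Choose $B\geq1$ such that
\[
\E\bigl[|\xi_0|\mathbf 1_{\{|\xi_0|>B\}}\bigr]<\delta,
\]
and let $K$ be the corresponding constant. By Birkhoff's theorem, almost surely $P_n$ satisfies \eqref{eq:size} for all large $n$.

Let $X_n$ be the set of exceptions in Theorem~\ref{thm:count}. For large $n$, Lemma~\ref{lem:information} gives
\[
\Prob(E_{n+1}\cap\{P_n\in X_n\})\le e^{cn}e^{-2c(n+1)}\le e^{-cn}.
\]
By the Borel--Cantelli lemma, almost surely for all large $n$ we have
\begin{equation}\label{eq:factorization}
P_n=JI\quad\text{with }J,I\in\Z[x],\ I\text{ irreducible and }M(J)\le K .
\end{equation}

It remains to bound the degree of $J$. For $1\le d\le n$, let $G_{n,d}$ be the event that $P_n$ is divisible by an integer polynomial of degree exactly $d$ and Mahler measure at most $K$. Given such a polynomial and $\xi_d,\dots,\xi_n$, at most one value of $(\xi_0,\dots,\xi_{d-1})$ produces a multiple of it. Lemmas~\ref{lem:information} and~\ref{lem:few} therefore give
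\[
\Prob(E_d\cap G_{n,d})\le N(d,K)e^{-2cd}\ll e^{-cd}.
\]
Hence, uniformly in $n$ and $k$,
\begin{equation}\label{eq:tail}
\Prob\Bigl(\bigcup_{k<d\le n}(E_d\cap G_{n,d})\Bigr)\ll e^{-ck}.
\end{equation}

For $k=(2/c)\log n$ the right side of \eqref{eq:tail} is summable in $n$. Since $E_d$ almost surely occurs for all large $d$, we conclude that almost surely $\deg J\le(2/c)\log n$ in \eqref{eq:factorization} for all large $n$. This is the first assertion.

For the second, choose a fixed $k$ so large that both $\Prob(\bigcup_{d>k}E_d^c)$ and the left side of \eqref{eq:tail} are at most $\varepsilon/3$, for all $n$. For large $n$, a factorization as in the first assertion exists with probability at least $1-\varepsilon/3$. We may thus take $\mathcal J$ to be the finite set of nonzero integer polynomials of degree at most $k$ and Mahler measure at most $K$.
\end{proof}

To prove Theorem~\ref{thm:main}, we have to rule out each fixed nonzero root.

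\begin{proposition}\label{prop:root}
Let $\xi$ be as in Theorem~\ref{thm:main}. For every $\alpha\in\C\setminus\{0\}$ we have $\Prob(P_n(\alpha)=0)\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Let $\mathcal G_j$ be the $\sigma$-algebra generated by the $\xi_i$ with $i\ne j$, and put $\rho(a)=\Prob(\xi_0=a\mid\mathcal G_0)$. By hypothesis there are integers $a\ne b$ such that $\mu=\min(\rho(a),\rho(b))$ has $\E\mu>0$. With the convention $0/0=0$, define
\[
f=\mathbf 1_{\{\xi_0=a\}}\frac{\mu}{\rho(a)},\qquad
g=\mathbf 1_{\{\xi_0=b\}}\frac{\mu}{\rho(b)},
\]
and put $f_j=f\circ\sigma^j$ and $g_j=g\circ\sigma^j$. These functions take values in $[0,1]$, and
\begin{equation}\label{eq:balanced}
\E[f_j\mid\mathcal G_j]=\E[g_j\mid\mathcal G_j]=\mu\circ\sigma^j .
\end{equation}
For $0\le j\le n$, the variable $P_n(\alpha)-\xi_j\alpha^j$ is $\mathcal G_j$-measurable. Also, $f_j$ vanishes unless $\xi_j=a$, and $g_j$ vanishes unless $\xi_j=b$. So for all $t\in\C$ and $\Omega\in\mathcal G_j$, equation \eqref{eq:balanced} gives
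\begin{equation}\label{eq:switch}
\E\bigl[f_j\mathbf 1_\Omega\mathbf 1_{\{P_n(\alpha)=t\}}\bigr]
=\E\bigl[g_j\mathbf 1_\Omega\mathbf 1_{\{P_n(\alpha)=t+(b-a)\alpha^j\}}\bigr].
\end{equation}

Suppose first that $\alpha$ is not a root of unity. Then the numbers $(b-a)\alpha^j$ are distinct. Sum \eqref{eq:switch} over $j$, with $t=0$ and $\Omega$ the whole space, to get
\[
\E\Bigl[\mathbf 1_{\{P_n(\alpha)=0\}}\cdot\frac1{n+1}\sum_{j=0}^nf_j\Bigr]\le\frac1{n+1}.
\]
The average of the $f_j$ converges in $L^1$ to the constant $\E\mu>0$. Hence $\Prob(P_n(\alpha)=0)\to0$.

Now suppose that $\alpha^k=1$. As $\sigma$ is ergodic, every $\sigma^k$-invariant event of positive probability has probability at least $1/k$. The $\sigma^k$-invariant events are therefore generated, up to null sets, by finitely many atoms. Fix such an atom $\Omega$. It suffices to prove that $\nu_n(0)\to0$, where
\[
\nu_n(t)=\Prob(\Omega\cap\{P_n(\alpha)=t\}).
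\]
We can approximate $\Omega$ by cylinder events and move these arbitrarily far to the right with powers of $\sigma^k$. Hence, for every $j$, the event $\Omega$ agrees up to a null set with an event in $\mathcal G_j$, and \eqref{eq:switch} applies to it.

For $0\le l<k$, consider the average of the $f_j$ over $0\le j\le n$ with $j\equiv l\pmod k$. On $\Omega$ it converges in $L^1$ to the constant $\gamma_l=\E[f_l\mid\Omega]$. By \eqref{eq:balanced}, the corresponding average of the $g_j$ has the same limit on $\Omega$. By the ergodicity of $\sigma$, the mean of $\gamma_0,\dots,\gamma_{k-1}$ is $\E\mu$. So we may choose $l$ with $\gamma_l>0$.

Put $\Delta=(b-a)\alpha^l\ne0$. Averaging \eqref{eq:switch} over $j\equiv l\pmod k$ and dividing by $\gamma_l$, we obtain
\[
\sup_{t\in\C}|\nu_n(t)-\nu_n(t+\Delta)|\longrightarrow0 .
\]
For every fixed integer $R\ge1$ it follows that
\[
R\,\nu_n(0)\le\sum_{i=0}^{R-1}\nu_n(i\Delta)+o(1)\le1+o(1).
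\]
As $R$ is arbitrary, $\nu_n(0)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\xi_0$ is not a function of all the other terms, it is not a function of the later ones. So $\xi$ has positive entropy, and in particular $\Prob(\xi_0\ne0)>0$. Let $\varepsilon>0$ and take $\mathcal J$ from Theorem~\ref{thm:entropy}. The members of $\mathcal J$ have finitely many nonzero roots in total. By Proposition~\ref{prop:root}, the probability that $P_n$ vanishes at one of them tends to zero.

For large $n$ we therefore have, with probability at least $1-2\varepsilon$, a factorization $P_n=JI$ in which $I$ is irreducible and $J$ has no nonzero root. If moreover $\xi_0\ne0$, then $J$ is a nonzero constant and $P_n$ is irreducible. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{BBB+18}

\bibitem[BSHKP]{BSHKP}
L.~Bary-Soroker, D.~Hokken, G.~Kozma and B.~Poonen, \emph{Irreducibility of Littlewood polynomials of special degrees}, arXiv:2308.04878.

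\bibitem[BSKK23]{BSKK23}
L.~Bary-Soroker, D.~Koukoulopoulos and G.~Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. \textbf{233} (2023).

\bibitem[BSK20]{BSK20}
L.~Bary-Soroker and G.~Kozma, \emph{Irreducible polynomials of bounded height}, Duke Math. J. \textbf{169} (2020).

\bibitem[BBK26]{BBK26}
G.~Blachar, E.~Breuillard and G.~Kozma, \emph{Galois groups of random polynomials of large degree}, arXiv:2609.40123.

\bibitem[BSW18]{BSW18}
A.~Borichev, M.~Sodin and B.~Weiss, \emph{Spectra of stationary processes on $\Z$}, in: 50 Years with Hardy Spaces, Birkh\"auser, 2018.

\bibitem[BBB+18]{BBBSWW18}
C.~Borst, E.~Boyd, C.~Brekken, S.~Solberg, M.~M.~Wood and P.~M.~Wood, \emph{Irreducibility of random polynomials}, Exp. Math. \textbf{27} (2018).

\bibitem[BV19]{BV19}
E.~Breuillard and P.~P.~Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019).

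\bibitem[CV01]{CV01}
S.-J.~Chern and J.~D.~Vaaler, \emph{The distribution of values of Mahler's measure}, J. Reine Angew. Math. \textbf{540} (2001).

\bibitem[DK98]{DK98}
A.~Dubickas and S.~V.~Konyagin, \emph{On the number of polynomials of bounded measure}, Acta Arith. \textbf{86} (1998).

\bibitem[Kog26]{Kog26}
C.~Kogler, \emph{The Odlyzko--Poonen conjecture on irreducibility of random polynomials}, arXiv:2609.26771.

\bibitem[Kon99]{Kon99}
S.~V.~Konyagin, \emph{On the number of irreducible polynomials with $0,1$ coefficients}, Acta Arith. \textbf{88} (1999).

\bibitem[MO90]{MO90}
J.~E.~Mazo and A.~M.~Odlyzko, \emph{Lattice points in high-dimensional spheres}, Monatsh. Math. \textbf{110} (1990).

\bibitem[OP93]{OP93}
A.~M.~Odlyzko and B.~Poonen, \emph{Zeros of polynomials with $0,1$ coefficients}, Enseign. Math. \textbf{39} (1993).

\bibitem[SV86]{SV86}
M.~Santha and U.~V.~Vazirani, \emph{Generating quasi-random sequences from semi-random sources}, J. Comput. System Sci. \textbf{33} (1986).

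\bibitem[vdVW96]{vdVW96}
A.~W.~van der Vaart and J.~A.~Wellner, \emph{Weak Convergence and Empirical Processes}, Springer, 1996.

\end{thebibliography}

\end{document}
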